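\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AQ}{\mathcal{A}_Q}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\pt}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\title{The Order Gap for Harmonic Maps into Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regularity theory of harmonic maps into Euclidean buildings rests on a gap found by Gromov and Schoen: the order at a point is either $1$ or at least $1+\epsilon$. Their $\epsilon$ comes from a compactness argument. We show that it is governed by the Coxeter number $h$ of the building. For domains of any dimension $m$ the gap is at least $c(m)/h$, while examples show that it can be $1/h$. On Euclidean domains the differential is H\"older continuous with every exponent below our bound for the gap. In dimension three we find the sharp leading term, $1/h+O(h^{-2})$, and the exact value $1/3$ for buildings of type $A_2$. As an application, we obtain a Liouville theorem for harmonic maps into symmetric spaces.
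\end{abstract}

\maketitle

\section{Introduction}

In \cite{GS}, Gromov and Schoen prove that a harmonic map into a locally finite Euclidean building is smooth away from a set of codimension $2$, and they deduce $p$-adic superrigidity in rank one. Sun \cite{Sun} and Breiner, Dees and Mese \cite{BDM} remove the assumption of local finiteness. Dees \cite{Dees} shows that, for locally finite targets, the singular set is $(m-2)$-rectifiable, and he obtains Minkowski bounds for its points of high order. All of these results depend on the \emph{order gap}: there is an $\epsilon>0$ such that no point has order strictly between $1$ and $1+\epsilon$.

This number measures how regular the map is across its singular set, since the gradient decays at least like $r^\epsilon$ at a point of high order. For trees the best value is $1/2$ in every dimension; see Soave and Terracini \cite{ST}, and Simon and Wickramasekera \cite{SW} for two-valued harmonic functions. For two-dimensional domains, Breiner and Dees \cite{BD} show that all orders are rational, with denominator dividing the order of the Weyl group. When the rank is arbitrary and the domain has dimension at least three, the arguments of \cite{GS,BDM} give no value for $\epsilon$. The difficulty is that a homogeneous map is then singular on the unit sphere, so it cannot be found by solving an ordinary differential equation.

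The same difficulty arises for $Q$-valued $C^1$ harmonic functions, which model branched minimal graphs. Their H\"older theory is the subject of recent work of Stanbury \cite{St} and Luchese \cite{Lu1,Lu2}. In the Schauder estimates of \cite{Lu1}, for example, the threshold for the exponent is $1/Q$ in the plane and a number $\delta$, depending on the dimensions and on $Q$, otherwise.

In this paper we determine the gap, up to a dimensional factor, in all ranks and all dimensions. Below, $X$ is a complete Euclidean building, not necessarily locally finite, with nontrivial finite Weyl group $W$ acting on $V=\R^r$. We write $h$ for the largest Coxeter number of an irreducible factor of $W$. For the building of $SL_n$, we have $h=n$.

\begin{theorem}\label{gap}
For every $m\geq2$ there is a $c(m)>0$ with the following property. If $u:\Omega\to X$ is a nonconstant harmonic map from an $m$-dimensional Riemannian domain, then at every $x\in\Omega$
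\[
\Ord_u(x)=1\qquad\text{or}\qquad \Ord_u(x)\geq1+\frac{c(m)}{h}.
\]
Moreover, for fixed $h$ the gap has a positive lower bound which does not depend on $m$.
\end{theorem}

On the regular set, the differential $du$ is well defined as a map into the metric space $\Hom(\R^m,V)/W$.

\begin{theorem}\label{holder}
Let $u:B_1\subset\R^m\to X$ be harmonic and let $0<\beta<c(m)/h$. Then $du$ extends continuously across the singular set, and
\[
[du]_{C^{0,\beta}(B_{1/2})}\leq C(m,W,\beta)\Big(\int_{B_1}|\nabla u|^2\Big)^{1/2}.
\]
\end{theorem}

The dependence on $h$ in both theorems is the best possible.

\begin{proposition}\label{sharp}
Let $X$ be the Euclidean cone over a thick irreducible spherical building. For every $m\geq2$ there is a harmonic map $\R^m\to X$ which has order $1+1/h$ at the origin, and whose differential is not $C^{0,\beta}$ for any $\beta>1/h$.
\end{proposition}

In dimension three we also find the leading constant. Let $Q(W)$ be the least integer such that $V$ is spanned by $W$-orbits having at most $Q(W)$ elements each. It is at most $h$ in types $A$, $B$, $C$ and $I_2$, and at most $h+2$ in type $D$.

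\begin{theorem}\label{three}
When $m=3$, Theorems \ref{gap} and \ref{holder} hold with $c(m)/h$ replaced by
\[
\sqrt{1+\frac2Q}-1\;>\;\frac1Q-\frac1{2Q^2},\qquad Q=Q(W).
\]
If $W$ has type $A_2$, they hold with the optimal value $1/3$.
\end{theorem}

Since buildings are the asymptotic cones of symmetric spaces, these results have a consequence for smooth harmonic maps.

\begin{corollary}\label{liouville}
Let $Y$ be a symmetric space of noncompact type with Weyl group $W$, and let $u:\R^m\to Y$ be harmonic. Suppose that $d(u(x),u(0))\leq C(1+|x|)^{1+\beta}$, where $\beta<c(m)/h$, or where $m=3$ and $\beta$ is below the bound of Theorem \ref{three}. Then $u$ is totally geodesic.
\end{corollary}

It is natural to expect that the gap is exactly $1/h$ in every dimension. We do not prove this. For $m\geq4$ our constant $c(m)$ is computable but small, and for $m=3$ an error of order $h^{-2}$ remains.

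All of the lower bounds come from statements about multivalued vector fields, which also apply to the gradients of $Q$-valued harmonic functions. We state these in Subsection \ref{key} and deduce the theorems above from them there.

\section{Preliminaries}

Subsection \ref{buildings} recalls what we need about harmonic maps into buildings. In Subsection \ref{fields} we pass from such a map to a multivalued vector field. Subsection \ref{key} contains the key theorems, and Subsection \ref{outline} outlines their proofs.

\subsection{Euclidean Buildings and the Order}\label{buildings}

We use the definition of Kleiner and Leeb \cite{KL}. Thus $X$ is a complete CAT(0) space covered by isometric charts $\iota:V\to X$, whose images are the apartments. Any two charts differ on their overlap by an affine isometry with linear part in $W$.

The following table gives, for each irreducible $W$, the Coxeter number and the size of one nonzero orbit.
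\[
\begin{array}{c|cccccccccc}
W&A_r&B_r=C_r&D_r&I_2(k)&E_6&E_7&E_8&F_4&H_3&H_4\\\hline
h&r+1&2r&2r-2&k&12&18&30&12&10&30\\
\text{orbit}&r+1&2r&2r&k&27&56&240&24&12&120
\end{array}
\]
A nonzero orbit spans an irreducible representation, so in all cases
\begin{equation}\label{Qh}
Q(W)\leq8h.
\end{equation}

A map is {\bf harmonic} if it locally minimizes the energy of \cite{KS1}. For a nonconstant harmonic map we put
\[
\Ord_u(x,s)=\frac{s\int_{B_s(x)}|\nabla u|^2}{\int_{\partial B_s(x)}d^2(u,u(x))},\qquad \Ord_u(x)=\lim_{s\to0}\Ord_u(x,s).
\]
The limit exists and is at least $1$. On a Euclidean domain, $\Ord_u(x,s)$ is nondecreasing in $s$ \cite[Section 2]{GS}. A point is {\bf regular} if one of its neighborhoods is mapped into a single apartment. The other points form the {\bf singular set} $\Si(u)$.

\begin{theorem}\label{known}
Let $u:\Omega\to X$ be harmonic, where $\Omega$ has dimension $m$.
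\begin{enumerate}
\item \cite[Section 2.4]{KS1} The map $u$ is locally Lipschitz. If $u'$ is another harmonic map, then $d^2(u,u')$ is subharmonic.
\item \cite[Theorem 6.4]{GS}, \cite[Theorem 1.1]{BDM} The set $\Si(u)$ is closed and has Hausdorff dimension at most $m-2$.
\item \cite[Section 3]{GS}, \cite[Section 2]{BDM} If $u$ is nonconstant and $\alpha=\Ord_u(x)$, there is a nonconstant harmonic map $u_*$ from $B_1\subset\R^m$ to a building with the same Weyl group which is {\bf homogeneous of order $\alpha$}. That is, for each $y$ the curve $t\mapsto u_*(ty)$ runs along a geodesic, and $d(u_*(ty),u_*(0))=t^\alpha d(u_*(y),u_*(0))$.
\end{enumerate}
\end{theorem}

\subsection{Multivalued Harmonic Fields}\label{fields}

Let $\AQ(\R^m)$ be Almgren's space of unordered $Q$-tuples of points in $\R^m$. We follow \cite{DS1} for Sobolev maps $F=\sum_j\pt{F_j}$ into this space. We write $|F|^2=\sum_j|F_j|^2$ and $|DF|^2=\sum_j|DF_j|^2$, and we denote the mean $\frac1Q\sum_jF_j$ by $\overline F$.

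\begin{definition}
A {\bf $Q$-valued harmonic field} on an open set $U\subset\R^m$ is a locally bounded map $F\in W^{1,2}_{\rm loc}(U,\AQ(\R^m))$ such that, almost everywhere, each matrix $DF_j$ is symmetric and has trace zero. It is {\bf homogeneous of degree $\epsilon$} if $F(tx)=\sum_j\pt{t^\epsilon F_j(x)}$ for $t>0$.

We let $\epsilon(m,Q)$ be the infimum of the positive degrees of nonzero homogeneous $Q$-valued harmonic fields on $\R^m$.
\end{definition}

We may add variables or zero sheets to a field, so $\epsilon(m,Q)$ is nonincreasing in both arguments. Linear fields show that $\epsilon(m,Q)\leq1$ for $m\geq2$.

Let $u:U\to X$ be harmonic and let $\mathcal O\subset V$ be a $W$-orbit. Near a regular point we can write $u=\iota\circ v$, where $v$ is a classical harmonic map into $V$. We set
\[
F^{\mathcal O}=\sum_{\xi\in\mathcal O}\pt{\nabla\langle\xi,v\rangle}.
\]
A change of chart permutes the terms, so $F^{\mathcal O}$ is well defined on $U\setminus\Si(u)$.

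\begin{lemma}\label{tofield}
The map $F^{\mathcal O}$ is a harmonic field on $U$. If $U=B_1$, then
\begin{equation}\label{hessian}
\int_{B_{3/4}\setminus\Si(u)}|D^2v|^2\leq C(m)\int_{B_1}|\nabla u|^2.
\end{equation}
If $u$ is homogeneous of order $\alpha$, then $F^{\mathcal O}$ is homogeneous of degree $\alpha-1$.
\end{lemma}

\begin{proof}
Local boundedness follows from the Lipschitz bound. For a fixed vector $e$, the functions $t^{-2}d^2(u(x+te),u(x))$ are subharmonic and locally uniformly bounded. On the regular set they converge to $|\partial_ev|^2$ as $t\to0$. Hence $\Delta|\nabla u|^2$ is a nonnegative Radon measure. Its restriction to the regular set is $2|D^2v|^2\,dx$. Testing with a cutoff function gives \eqref{hessian}, and shows that $|DF^{\mathcal O}|$ is locally square integrable on $U$. Almost every line in a given direction misses $\Si(u)$, so $F^{\mathcal O}\in W^{1,2}_{\rm loc}$. The differentials of its sheets are Hessians of harmonic functions, and so they are symmetric with trace zero.

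Now let $u$ be homogeneous, and put $R=x\cdot\nabla$. On the regular set we have $R(R-\alpha)v=0$, and therefore $(R+1)(R+1-\alpha)\nabla v=0$. Almost every open ray from the origin misses $\Si(u)$. Along such a ray, each sheet of $F^{\mathcal O}$ has the form $a|x|^{-1}+b|x|^{\alpha-1}$. The sheet is bounded, so $a=0$.
\end{proof}

\subsection{Key Theorems}\label{key}

Our main results follow from the next three theorems.

\begin{theorem}\label{keygap}
There is a $c_1(m)>0$ such that $\epsilon(m,Q)\geq c_1(m)/Q$ for all $Q$. Moreover,
\begin{equation}\label{dimfree}
\epsilon(m,Q)\geq\min\{\tfrac14,\ \epsilon(36Q^2,Q)\}\qquad\text{for all }m.
\end{equation}
\end{theorem}

\begin{theorem}\label{keythree}
We have $\epsilon(3,Q)\geq\sqrt{1+2/Q}-1$ for all $Q\geq2$, and $\epsilon(3,3)\geq1/3$.
\end{theorem}

\begin{theorem}\label{keydecay}
Let $0<\beta<\epsilon(m,Q)$, and let $F$ be a $Q$-valued harmonic field on a neighborhood of $\overline{B_1}\subset\R^m$. Then for $0<s\leq1$,
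\[
\int_{B_s}|DF|^2\leq C(m,Q,\beta)\,s^{m-2+2\beta}\int_{B_1}|DF|^2.
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{gap}, \ref{holder} and \ref{three}]
Let $Q=Q(W)$, and fix finitely many orbits, each with at most $Q$ elements, which span $V$.

Suppose that $\alpha=\Ord_u(x)>1$, and take $u_*$ as in Theorem \ref{known}. Since $u_*$ is nonconstant, one of its fields $F^{\mathcal O}$ is nonzero. By Lemma \ref{tofield}, this field extends to a homogeneous harmonic field of degree $\alpha-1$ on $\R^m$. Thus $\alpha-1\geq\epsilon(m,Q)$. The statements about the order now follow from \eqref{Qh} and Theorems \ref{keygap} and \ref{keythree}, with $c(m)=c_1(m)/8$.

Next let $u:B_1\to X$ be harmonic and let $\beta<\epsilon(m,Q)$. The functions $|D^2v|^2$ and $\sum_{\mathcal O}|DF^{\mathcal O}|^2$ are comparable, with constants depending on $W$. By Theorem \ref{keydecay} and \eqref{hessian},
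\[
\int_{B_s(x)}|D^2v|^2\leq Cs^{m-2+2\beta}\int_{B_1}|\nabla u|^2\qquad\text{for }x\in B_{5/8},\ s\leq\tfrac18.
\]
For each $T\in\Hom(\R^m,V)/W$, the function $\dist(du,T)$ is absolutely continuous on almost every line, and its gradient is bounded by $|D^2v|$. Morrey's lemma gives a H\"older bound for this function which does not depend on $T$. Taking for $T$ the values of $du$ at regular points, we obtain the estimate on the regular set. The extension follows because that set is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
Assume that $u$ is nonconstant, fix $x_0$, and let $I(s)$ be the mean of $d^2(u,u(x_0))$ over $\partial B_s(x_0)$. Since $\Delta d^2(u,u(x_0))\geq2|\nabla u|^2$, we have $sI'/I\geq2\Ord_u(x_0,s)$. Hence $I(s)\to\infty$, and $\alpha=\lim_{s\to\infty}\Ord_u(x_0,s)$ is at most $1+\beta$.

As $I$ grows polynomially, there are radii $s_k\to\infty$ for which $I(s_k)/I(s_k/2)$ is bounded. Consider the maps $u(x_0+s_k\,\cdot)$ from $B_1$ to $(Y,I(s_k)^{-1/2}d)$. They have bounded energy. By \cite[Theorem 3.11]{KS2}, in the ultralimit form used in \cite[Section 2]{BDM}, a subsequence converges to a harmonic map into an asymptotic cone of $Y$, and the energy measures converge as well. The cone is a Euclidean building with Weyl group $W$ \cite[Theorem 5.2.1]{KL}. The limit map is nonconstant by our choice of $s_k$, and its order at the origin is $\alpha$. Therefore $\alpha=1$.

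It follows that $\Ord_u(x_0,s)=1$ for all $s$, so $u$ is homogeneous of order $1$ about $x_0$ \cite[Lemma 3.2]{GS}. Since $x_0$ was arbitrary, $u$ maps segments to constant speed geodesics.
\end{proof}

\subsection{Outline of the Argument}\label{outline}

Section \ref{variational} records that the energy of a harmonic field is a sum of Jacobians. In particular, such fields minimize the Dirichlet energy, and Almgren's theory applies to them. The identity behind this is classical, and differentials of multivalued harmonic functions are also studied in \cite{St,Lu2}. We claim no novelty for that section, or for the existence of some H\"older exponent.

The main argument is in Section \ref{image}, where we study the image of a homogeneous field of degree $\epsilon$ and energy $E$. We show that a planar set of area at most $CE$ carries a Jacobian mass of at least $cE$. We then use optimal transport to show that a set of area $a$ carries a mass of at most $C\sqrt{aQ\epsilon E}$. Together these give $Q\epsilon\geq c$.

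In Section \ref{discriminant} we treat $m=3$. There the logarithm of the discriminant is almost subharmonic on the sphere, which bounds the number of branch points from above. The Riemann--Hurwitz formula bounds the same number from below. Section \ref{decay} proves Theorem \ref{keydecay}, and Section \ref{examples} proves Proposition \ref{sharp}.

\section{Variational Formulae for Harmonic Fields}\label{variational}

We use coordinates $(x,p)$ on $\R^m\times\R^m$. For a matrix $A$, we write $J_{ab}(A)=A_{aa}A_{bb}-A_{ab}A_{ba}$. Expanding both sides shows that
\begin{equation}\label{algebra}
|A|^2+2\sum_{a<b}J_{ab}(A)=(\tr A)^2+\sum_{a<b}(A_{ab}-A_{ba})^2.
\end{equation}

\begin{lemma}\label{stokes}
Let $B$ be a ball and let $F\in W^{1,2}(B,\AQ(\R^m))$ be bounded. Let $\omega$ be a smooth $(m-1)$-form on $B\times\R^m$ which vanishes for $x$ outside a compact subset of $B$. If every term of $d\omega$ contains at most two factors $dp_a$, then
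\[
\int_B\sum_j(\mathrm{id},F_j)^*d\omega=0.
\]
\end{lemma}

\begin{lemma}\label{minimizing}
Harmonic fields locally minimize the Dirichlet energy. A locally uniform limit of $Q$-valued harmonic fields with locally bounded energies is a harmonic field.
\end{lemma}

The first statement of Lemma \ref{minimizing} lets us use the following results of Almgren \cite{Al}; see \cite[Chapter 3]{DS1}. For a map defined near the origin, put
\[
\Theta(s)=s^{2-m}\int_{B_s}|DF|^2,\qquad H(s)=s^{1-m}\int_{\partial B_s}|F|^2,\qquad N(s)=\frac{\Theta(s)}{H(s)}.
\]

\begin{theorem}[Almgren]\label{almgren}
Let $F:B_1\to\AQ(\R^m)$ minimize the Dirichlet energy.
\begin{enumerate}
\item There is a $\gamma=\gamma(m,Q)>0$ such that $[F]^2_{C^{0,\gamma}(B_s)}\leq C(m,Q,s)\,\Theta(1)$ for $s<1$.
\item Outside a closed singular set of dimension at most $m-2$, the map $F$ is locally a sum of smooth harmonic sheets, any two of which are identical or disjoint.
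\item If $F$ is not identically zero, then $H>0$, $sH'=2\Theta$, and $N$ is continuous and nondecreasing. If in addition $F(0)=Q\pt0$, then the maps $H(s)^{-1/2}F(s\,\cdot)$ have locally bounded energies as $s\to0$. A subsequence converges locally uniformly to a nonzero map which is homogeneous of degree $N(0+)>0$.
\item If $\chi\in C_c^\infty(B_1)$ and $Y$ is a smooth vector field near the range of $F$, then
\begin{equation}\label{outer}
\int\chi\sum_j\tr\big(DY(F_j)\,DF_j\,DF_j^T\big)=-\int\sum_jY(F_j)\cdot(DF_j\nabla\chi).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{stokes}]
If $F$ is Lipschitz, its graph is a current without boundary in $B\times\R^m$ \cite[Theorem 2.1]{DS2}, and the formula holds. In general, we apply the usual Lipschitz truncation through Almgren's embedding and retraction \cite[Chapter 2]{DS1}. This gives uniformly bounded maps $F^\lambda$, with Lipschitz constants at most $C\lambda$, such that $\lambda^2|\{F^\lambda\neq F\}|\to0$ as $\lambda\to\infty$. The integrands for $F$ and $F^\lambda$ agree almost everywhere on $\{F^\lambda=F\}$. Elsewhere, by the hypothesis on $d\omega$, they are bounded by $C(1+|DF|^2)$ and $C(1+\lambda^2)$ respectively. We may therefore pass to the limit.
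\end{proof}

\begin{proof}[Proof of Lemma \ref{minimizing}]
Let $B$ be a ball compactly contained in the domain, and let $G$ agree with $F$ outside a compact set $K\subset B$. Projecting its values onto a large ball, we may assume that $G$ is bounded. Choose $\chi\in C_c^\infty(B)$ equal to $1$ near $K$. Apply Lemma \ref{stokes} to both maps, with
\[
\omega=\chi(x)\,p_a\,dp_b\wedge\bigwedge_{c\neq a,b}dx_c .
\]
Subtracting, we find that $\sum_jJ_{ab}(DF_j)$ and $\sum_jJ_{ab}(DG_j)$ have the same integral over $B$. The right side of \eqref{algebra} vanishes for $DF_j$ and is nonnegative for $DG_j$. Hence $\int_B|DF|^2\leq\int_B|DG|^2$.

For the second statement we induct on $Q$. The limit $F$ is continuous and lies in $W^{1,2}_{\rm loc}$. The means converge weakly, so $\overline F$ is a harmonic field. This settles the case $Q=1$. In general, $DF_j=D\overline F$ almost everywhere on the set where $F=Q\pt{\overline F}$. Near any other point, the values of $F$ form two separated groups. The approximating fields then split in the same way, and the inductive hypothesis applies to each group.
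\end{proof}

\section{The Image of a Homogeneous Field}\label{image}

In this section we prove Theorem \ref{keygap}. Since $\epsilon(m,Q)$ is nonincreasing in $m$, it is enough to work under the following assumption.

\begin{assumption}\label{hom}
We have $m\geq3$, and $F$ is a nonzero $Q$-valued harmonic field on $\R^m$ which is homogeneous of degree $\epsilon\in(0,1]$.
\end{assumption}

We write $E=\int_{B_1}|DF|^2$. Since $H(s)=s^{2\epsilon}H(1)$ and $sH'=2\Theta$, we have
\begin{equation}\label{energy}
E=\epsilon\int_{\partial B_1}|F|^2>0,\qquad\int_{B_{1/2}}|DF|^2\geq2^{-m}E.
\end{equation}
Fix $\chi\in C_c^\infty(B_1)$, depending only on $m$, with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/2}$. By \eqref{algebra}, $|DF_j|^2=-2\sum_{a<b}J_{ab}(DF_j)$. After permuting the coordinates, we may therefore assume that
\begin{equation}\label{signed}
\Big|\int\chi\sum_jJ_j\Big|\geq c_0E,\qquad\text{where }J_j=J_{12}(DF_j),\quad c_0=\frac{2^{-m}}{m(m-1)}.
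\end{equation}
We write $x=(z,y)\in\R^2\times\R^{m-2}$, and we let $f_j\in\R^2$ consist of the first two components of $F_j$. Thus $J_j=\det D_zf_j$. For a Borel set $G\subset\R^2$, we define
\[
\mu(G)=\int_{B_1}\sum_j\mathbf 1_G(f_j)\,|J_j|\,dx.
\]

The next two lemmas bound $\mu$ in opposite directions. It is essential that their constants do not depend on $Q$.

\begin{lemma}\label{concentration}
Under Assumption \ref{hom}, there is a Borel set $G\subset\R^2$ with $|G|\leq C(m)E$ and $\mu(G)\geq c_0E/2$.
\end{lemma}

\begin{lemma}\label{transport}
Under Assumption \ref{hom}, every Borel set $G\subset\R^2$ satisfies
\[
\mu(G)\leq C(m)\sqrt{|G|\,Q\,\epsilon\,E}.
\]
\end{lemma}

To motivate these, consider the field on $\R^m=\mathbb C\times\R^{m-2}$ whose sheets are the $Q$ branches of $\bar z^{1/Q}$. Its energy is comparable to $1$, its sheets together cover the unit disc, and $Q\epsilon=1$. Both lemmas are sharp for this field, up to the constants. For holomorphic functions of one variable, a bound for the variance in terms of the area of the image is due to Alexander, Taylor and Ullman \cite{ATU}. Lemma \ref{transport} replaces holomorphicity by optimal transport, in the manner of Castillon's proof of the Michael--Simon inequality \cite{Cas} and of Serre's inequality for positive tensors \cite{Se}.

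\begin{proof}[Proof of Lemma \ref{concentration}]
The map $(z,y)\mapsto(f_j(z,y),y)$ has Jacobian $J_j$. We apply the area formula to these maps on the regular set of $F$. It gives a function $\phi\in L^1(\R^2\times\R^{m-2})$ such that
\begin{equation}\label{push}
\int g\,\phi\,dp\,dy=\int\chi\sum_jg(f_j,y)\,J_j\,dx
\end{equation}
for every bounded Borel function $g$. This $\phi$ vanishes outside the images of the maps, so
\begin{equation}\label{support}
|\{\phi\neq0\}|\leq\int_{B_1}\sum_j|J_j|\leq E.
\end{equation}

We first show that $\phi$ has bounded variation in $y$. Given $g\in C_c^\infty(\R^2\times\R^{m-2})$ and an index $k$, set $\eta=dp_1\wedge dp_2\wedge\bigwedge_{l\neq k}dy_l$ and $\omega=\chi(x)\,g(p_1,p_2,y)\,\eta$. The derivatives of $g$ in $p_1$, $p_2$ and $y_l$, for $l\neq k$, do not contribute to $d\omega$. Hence
\[
d\omega=\chi\,\partial_{y_k}g\;dy_k\wedge\eta+g\,d\chi\wedge\eta,
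\]
and Lemma \ref{stokes} applies. The first term pulls back to $\pm\chi\,(\partial_{y_k}g)(f_j,y)J_j\,dx$. The pullback of the second is bounded by $C(m)\sup|g|\,|DF_j|^2$. By \eqref{push}, we obtain $|\int\phi\,\partial_{y_k}g|\leq C(m)E\sup|g|$. Consequently,
\begin{equation}\label{translate}
\int|\phi(p,y+w)-\phi(p,y)|\,dp\,dy\leq C_1(m)\,|w|\,E\qquad\text{for }w\in\R^{m-2}.
\end{equation}

Let $D\subset\R^{m-2}$ be the ball of radius $\rho=c_0/(4C_1)$ about the origin, and set
\[
G=\big\{p\in\R^2:\ |\{y:\phi(p,y)\neq0\}|>\tfrac12|D|\big\}.
\]
By \eqref{support}, $|G|\leq2E/|D|$. If $p\notin G$, then for every $y$ we have $\phi(p,y+w)=0$ for at least half of the points $w\in D$. For such $p$, it follows that
\[
|\phi(p,y)|\leq\frac2{|D|}\int_D|\phi(p,y+w)-\phi(p,y)|\,dw.
\]
Integrating and using \eqref{translate}, we see that the integral of $|\phi|$ over $\{p\notin G\}$ is at most $2C_1\rho E=c_0E/2$. On the other hand, $|\int\phi|\geq c_0E$ by \eqref{signed}. Taking $g=\mathbf 1_G(p)$ in \eqref{push}, we conclude that
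\[
\mu(G)\geq\Big|\int_{\{p\in G\}}\phi\Big|\geq\frac{c_0E}2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{transport}]
By inner regularity of $\mu$, we may assume that $G$ is compact. Let $D\subset\R^2$ be an open disc containing $G$ and all the values $f_j(x)$ for $x\in\overline{B_1}$. Given $a>|G|$, choose a smooth positive function $\varrho$ on $\overline D$ with $\varrho\geq1$ on $G$ and $\int_D\varrho=a$.

Consider the optimal transport of $\varrho\,dp$ to Lebesgue measure on the disc of area $a$ centered at the origin. By the theorems of Brenier \cite{Br} and Caffarelli \cite{Ca}, it is the gradient of a convex function $\varphi$ which is smooth in $D$. This function satisfies
\[
\det D^2\varphi=\varrho,\qquad|\nabla\varphi|\leq\sqrt{a/\pi}.
\]

We use \eqref{outer} with $Y(p)=(\nabla\varphi(p_1,p_2),0)$, and with radial cutoff functions increasing to the indicator function of $B_1$. Homogeneity gives $Df_j\,x=\epsilon f_j$, and so
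\begin{equation}\label{flux}
\int_{B_1}\sum_j\tr\big(D^2\varphi(f_j)\,Df_j\,Df_j^T\big)=\epsilon\int_{\partial B_1}\sum_j\nabla\varphi(f_j)\cdot f_j.
\end{equation}
For positive semidefinite $2\times2$ matrices we have $\tr(SM)\geq2\sqrt{\det S\det M}$. The Cauchy--Binet formula gives $\det(Df_jDf_j^T)\geq J_j^2$. The left side of \eqref{flux} is therefore at least $2\mu(G)$. By the Cauchy--Schwarz inequality and \eqref{energy}, the right side is at most
\[
\epsilon\sqrt{\frac a\pi}\,\Big(Q\,|\partial B_1|\int_{\partial B_1}|F|^2\Big)^{1/2}=C(m)\sqrt{a\,Q\,\epsilon\,E}.
\]
Letting $a$ decrease to $|G|$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keygap}]
Applying Lemma \ref{transport} to the set of Lemma \ref{concentration}, we find that
\[
\frac{c_0E}2\leq C(m)\,E\sqrt{Q\epsilon}.
\]
Hence $\epsilon\geq c_1(m)/Q$.

To prove \eqref{dimfree}, we count dimensions as in \cite{Li}. Let $F$ be nonzero and homogeneous of degree $0<\epsilon\leq1/4$. Suppose that $e\cdot F_j\equiv0$ for all $j$ and some $e\neq0$. Then $DF_j\,e=0$ by symmetry, so $F$ is the trivial extension of a harmonic field on $e^\perp$. After lowering $m$, we may thus assume that the quadratic form
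\[
\|e\|^2=\frac1{|\partial B_1|}\int_{\partial B_1}\sum_j(e\cdot F_j)^2
\]
is positive definite. It suffices to show that $m\leq36Q^2$ in this case.

The function $\sum_j(e\cdot F_j)^2$ is subharmonic, by \eqref{outer} with $Y(p)=(e\cdot p)e$. At a point of norm $1/m$, the normalized Poisson kernel of $B_1$ is at most $(1+\frac1m)(1-\frac1m)^{1-m}\leq6$. Using homogeneity, we obtain
\[
(e\cdot F_j(x))^2\leq6m^{2\epsilon}\|e\|^2\qquad\text{for }|x|=1\text{ and all }e,j.
\]
If $e_1,\dots,e_m$ are orthonormal for $\|\cdot\|$, this says that $\sum_k(e_k\cdot F_j(x))^2\leq6m^{2\epsilon}$. Summing over $j$ and averaging over the sphere gives $m\leq6Qm^{2\epsilon}\leq6Q\sqrt m$.
\end{proof}

\section{The Discriminant in Dimension Three}\label{discriminant}

We now prove Theorem \ref{keythree}. The starting point is a pointwise inequality, which is related to Dong's inequality for eigenfunctions on surfaces \cite{Dong}.

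\begin{lemma}\label{pointwise}
Let $w$ be a smooth nowhere vanishing vector field on an open cone in $\R^3$. Suppose that $w$ is homogeneous of degree $\epsilon$, and that $Dw$ is symmetric with trace zero. Then on the unit sphere,
\[
\Delta_{S^2}\log|w|\geq-\epsilon-\frac{\epsilon^2}2.
\]
\end{lemma}

We apply this to the differences of the sheets of a field. Let $F$ be a nonzero harmonic field on $\R^3$ which is homogeneous of degree $\epsilon\in(0,1)$. By Theorem \ref{almgren}, its singular set is a cone of dimension at most $1$. It meets $S^2$ in a closed set $Z$ of dimension zero, so $S^2\setminus Z$ is connected. The pairs $(x,F_j(x))$ form a finite covering space of $S^2\setminus Z$.

Choose a component of this covering on which the values are not identically zero, and let $q\leq Q$ be its degree. Its sheets, each taken once, form a $q$-valued harmonic field, because almost every line misses the singular set. We replace $F$ by this field, and $Z$ by the corresponding singular set. We call the resulting field {\bf irreducible}.

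The mean of an irreducible field is a classical harmonic field, homogeneous of degree $\epsilon\in(0,1)$, so it vanishes. In particular $q\geq2$. Near a point where its $q$ values are distinct, the field splits into single-valued harmonic fields. Hence $Z$ is exactly the set where two values coincide.

\begin{proposition}\label{hurwitz}
For an irreducible field the set $Z$ is finite, and the covering extends to a branched covering $\Sigma\to S^2$ of degree $q$. If $\Sigma$ has genus $g$, then
\begin{equation}\label{genus}
(1+\epsilon)^2\geq1+\frac2q+\frac{2g}{q(q-1)}.
\end{equation}
\end{proposition}

For the exact value when $Q=3$, we also need the quaternionic Pl\"ucker inequality of Ferus, Leschke, Pedit and Pinkall.

\begin{theorem}[\cite{FLPP}, Section 4]\label{plucker}
Let $L$ be a quaternionic holomorphic line bundle of degree $d$ and Willmore energy $\mathcal W$ over a closed Riemann surface of genus $g$. If $L$ has $k$ holomorphic sections which are linearly independent over $\mathbb H$, then
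\[
\frac{\mathcal W}{4\pi}\geq k\big((k-1)(1-g)-d\big).
\]
On the round sphere, the local solutions of the Dirac equation with eigenvalue $\lambda$ are the holomorphic sections of such a bundle, with $d=-1$ and $\mathcal W=4\pi\lambda^2$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{pointwise}]
Fix $x\in S^2$ and rescale $w$ so that $\nu=w(x)$ is a unit vector. Put $B=Dw(x)$. Choose an orthonormal basis $\nu,e,f$ with $x=t\nu+se$, where $t^2+s^2=1$. The components of $w$ are harmonic and $\tr B=0$, so at $x$ we have
\[
\Delta_{\R^3}\log|w|=|B|^2-2|B\nu|^2=2B_{ef}^2-2B_{ee}B_{ff}.
\]
Homogeneity gives $Bx=\epsilon\nu$, and hence
\[
tB_{\nu\nu}+sB_{\nu e}=\epsilon,\qquad tB_{\nu e}+sB_{ee}=0.
\]
Eliminating $B_{\nu e}$ yields $t^2B_{\nu\nu}-s^2B_{ee}=\epsilon t$. Since $B_{\nu\nu}=-B_{ee}-B_{ff}$, this means that $B_{ee}=-\epsilon t-t^2B_{ff}$. Therefore
\[
\Delta_{\R^3}\log|w|\geq2\epsilon\,tB_{ff}+2(tB_{ff})^2\geq-\frac{\epsilon^2}2.
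\]
Finally, homogeneity shows that $\Delta_{\R^3}\log|w|=\Delta_{S^2}\log|w|+\epsilon$ on $S^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hurwitz}]
Set $\kappa=q(q-1)(\epsilon+\epsilon^2/2)$, and consider the sum over ordered pairs
\[
P=\sum_{i\neq j}\log|F_i-F_j|.
\]
This is a continuous function from $S^2$ to $[-\infty,\infty)$, which equals $-\infty$ exactly on $Z$. By Lemma \ref{pointwise}, $\Delta P\geq-\kappa$ away from $Z$. In a conformal chart, add to $P$ a smooth function whose spherical Laplacian is $\kappa$. The sum satisfies the local mean value inequality away from $Z$, and it does so trivially on $Z$. It is therefore subharmonic. Thus $\sigma=\Delta P+\kappa$ is a nonnegative measure on $S^2$, of total mass $4\pi\kappa$.

We use the standard fact that if $P\leq b\log\dist(\cdot,x_0)+C$ near $x_0$, then $\sigma(\{x_0\})\geq2\pi b$. Since $F$ is $\gamma$-H\"older continuous, this holds with $b=2\gamma$ at every $x_0\in Z$. Hence $Z$ is finite, and the covering extends to a branched covering.

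Consider a point of $\Sigma$ over $x_0$ with ramification index $k$. In suitable conformal coordinates, the covering is $\zeta\mapsto\zeta^k$. On the punctured $\zeta$-disc the field is single-valued and bounded. It solves $\Delta_\zeta F=-\epsilon(1+\epsilon)\varrho F$, where $\varrho$ is the smooth conformal factor of the pulled-back metric. It therefore extends as a $C^1$ function of $\zeta$. Any two of these $k$ sheets differ by $O(\dist(\cdot,x_0)^{1/k})$, so together they contribute $k(k-1)/k=k-1$ to $b$. The other terms of $P$ are bounded above.

Summing over all points of $\Sigma$ and using the Riemann--Hurwitz formula, we obtain
\[
4\pi\kappa\geq2\pi\sum(k-1)=2\pi(2q-2+2g).
\]
This is \eqref{genus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keythree}]
Both bounds are less than $1$, so it suffices to consider irreducible fields of degree $\epsilon<1$. The first bound follows from \eqref{genus}, because $q\leq Q$.

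Now let $Q=3$. If $q=2$, or if $q=3$ and $g\geq1$, then \eqref{genus} gives $1+\epsilon\geq\sqrt2>4/3$. We may thus assume that $q=3$ and $g=0$, so that $\sum(k-1)=4$.

Suppose first that some point of $\Sigma$, lying over $x_0$, has ramification index $3$. The mean of $F$ vanishes, so $|F(x)|\leq C|x-x_0|^{1/3}$ near $x_0$. Center the functions $H$ and $N$ at $x_0$. Then $H(s)\leq Cs^{2/3}$ for small $s$, while homogeneity gives $H(s)\leq Cs^{2\epsilon}$ for large $s$. Since $sH'/H=2N$ is nondecreasing, we conclude that $1/3\leq N(0+)\leq\epsilon$.

Otherwise there are four simple branch points, and the monodromy group is $S_3$. The Galois closure $T\to S^2$ has degree $6$, and $T$ is a torus by the Riemann--Hurwitz formula. On $T$, the sheets $F_1,F_2,F_3$ are single-valued.

Fix a nonzero constant spinor $\psi_0$ on $\R^3$, and let $\psi_j=F_j\cdot\psi_0$ be the Clifford product. As $F_j$ has zero divergence and curl, $\psi_j$ is a harmonic spinor. It is homogeneous of degree $\epsilon$, so its restriction to the sphere solves the Dirac equation with eigenvalue $\pm(1+\epsilon)$, where the sign depends only on conventions. Pull the bundle of Theorem \ref{plucker} back to $T$. The pullback has $d=-6$ and $\mathcal W=24\pi(1+\epsilon)^2$. The $\psi_j$ are bounded holomorphic sections away from finitely many points, and hence are holomorphic everywhere.

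The deck group $S_3$ acts $\mathbb H$-linearly on the span of the $\psi_j$. The action is faithful, because these sections are distinct. As $\mathbb H\setminus\{0\}$ has only one element of order $2$, the span has dimension at least $2$. Theorem \ref{plucker} with $k=2$ and genus $1$ gives $6(1+\epsilon)^2\geq12$. Once again, $1+\epsilon\geq\sqrt2$.
\end{proof}

\section{The H\"older Estimate}\label{decay}

We prove Theorem \ref{keydecay} by induction on $Q$. We say that $F$ {\bf splits} on a ball if it is the sum of two harmonic fields there, each with fewer than $Q$ values. A field splits near any point where its values are not all equal.

\begin{lemma}\label{split}
Let $0<\beta<\epsilon(m,Q)$. There is a $\theta=\theta(m,Q,\beta)\in(0,1/2)$ with the following property. If $F$ is a nonzero $Q$-valued harmonic field near $\overline{B_1}$ with $\overline F=0$ and $N(1)\leq\beta$, then $F$ splits on $B_{2\theta}$.
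\end{lemma}

\begin{proof}
Suppose not. Then there are such fields $F^k$, with $H(1)=1$, which do not split on $B_{1/k}$. Their energies are at most $\beta$, and each satisfies $s^{2\beta}\leq H(s)\leq1$. By Theorem \ref{almgren} and Lemma \ref{minimizing}, a subsequence converges locally uniformly in $B_1$ to a harmonic field $F$ with mean zero. The limit also satisfies $H(s)\geq s^{2\beta}$, so it is nonzero and $N(0+)\leq\beta$.

If $F(0)\neq Q\pt0$, then $F(0)$ contains two distinct values. The fields $F^k$ then split on a fixed ball for large $k$, contrary to our assumption. If $F(0)=Q\pt0$, then Theorem \ref{almgren} and Lemma \ref{minimizing} produce a nonzero homogeneous harmonic field of degree $N(0+)\in(0,\beta]$. This contradicts $\beta<\epsilon(m,Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keydecay}]
We must show that $\Theta(s)\leq Cs^{2\beta}\Theta(1)$. For a single-valued field, $|DF|^2$ is subharmonic, and so $\Theta(s)\leq s^2\Theta(1)$. This proves the case $Q=1$. In general,
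\[
|DF|^2=Q|D\overline F|^2+\sum_j|D(F_j-\overline F)|^2,
\]
so we may assume that $\overline F=0$ and that $F$ is nonzero on $B_1$.

Let $s_1$ be the largest $s\in(0,1]$ with $N(s)\leq\beta$, and put $s_1=0$ if there is none. On $(s_1,1]$ we have $sH'/H>2\beta$. Hence
\[
\Theta(s)=N(s)H(s)\leq N(1)\,s^{2\beta}H(1)=s^{2\beta}\Theta(1)\qquad\text{for }s\geq s_1.
\]
If $s_1=0$, we are done. Otherwise, note that $\Theta=NH$ is nondecreasing. For $\theta s_1\leq s\leq s_1$, this gives
\[
\Theta(s)\leq\Theta(s_1)\leq\theta^{-2\beta}s^{2\beta}\Theta(1).
\]
Finally, $F$ splits on $B_{2\theta s_1}$ by Lemma \ref{split}. Since $\epsilon(m,\cdot)$ is nonincreasing, the inductive hypothesis applies to both summands. For $s\leq\theta s_1$ it gives
\[
\Theta(s)\leq C\Big(\frac s{\theta s_1}\Big)^{2\beta}\Theta(\theta s_1)\leq C\theta^{-2\beta}s^{2\beta}\Theta(1).\qedhere
\]
\end{proof}

\section{Sharpness}\label{examples}

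The examples realize the function $z^{1+1/h}$, with values in a Coxeter plane, as a single-valued map into a building.

\begin{proof}[Proof of Proposition \ref{sharp}]
In rank one we have $h=2$, and the example is the familiar map onto a tripod given by $|\operatorname{Re}z^{3/2}|$. We assume that the rank is at least two.

Divide the simple reflections into two classes, each consisting of commuting reflections, and let $w_+$ and $w_-$ be their products. We use the following standard facts \cite[Sections 3.17--3.19]{Hu}. There is a plane $\Pi\subset V$ on which $w_+$ and $w_-$ act as reflections. The unit circle of $\Pi$ meets the fundamental chamber in an arc $I$ of length $\pi/h$, whose endpoints are fixed by $w_+$ and $w_-$ respectively. Either alternating product of $h$ factors $w_\pm$ is the longest element of $W$, and the lengths of the factors add.

We construct chambers $C_0,\dots,C_{2h+2}=C_0$ of the spherical building such that the Weyl distance from $C_k$ to $C_{k+1}$ is $w_+$ for even $k$ and $w_-$ for odd $k$. First choose $C_{2h}$, $C_{2h+1}$ and $C_{2h+2}$ with the required distances. In a thick spherical building, any two chambers have a common opposite \cite[3.30]{Ti}. Let $C_h$ be opposite to both $C_0$ and $C_{2h}$. Minimal galleries of the appropriate types, from $C_0$ to $C_h$ and from $C_h$ to $C_{2h}$, supply the remaining chambers.

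Take the copy of $I$ in each $C_k$. Two consecutive chambers lie in a common apartment, where their arcs join to form an arc of a great circle. We obtain a closed unit speed curve $\Gamma$ of length $2\pi\alpha$, where $\alpha=1+1/h$. Define $u:\mathbb C\times\R^{m-2}\to X$ by
\[
u(\rho e^{i\vartheta},y)=\rho^\alpha\,\Gamma(\alpha\vartheta).
\]

This map is locally Lipschitz. Away from the axis $\{\rho=0\}$, it is locally the map $z^\alpha$ into a plane in an apartment. Projection onto an apartment does not increase energy, so $u$ is harmonic there. Let $u'$ be the minimizer with the boundary values of $u$ on a ball. Then $d^2(u,u')$ is bounded, has trace zero, and is subharmonic away from the axis. The axis has zero capacity, so $u=u'$. Thus $u$ is harmonic, and it is homogeneous of order $\alpha$. Finally, $|du|=\sqrt2\,\alpha\rho^{1/h}$, which is not H\"older continuous with any exponent greater than $1/h$.
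\end{proof}

\end{document}
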